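\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator*{\Res}{Res}
\newcommand{\cB}{\mathcal B}

\title{Linear Independence of $1$, $\zeta_2(5)$ and $\zeta_2(7)$.\\ By Divided Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $2$-adic zeta values $\zeta_2(5)$ and $\zeta_2(7)$ have recently been shown to be irrational, one at a time. We prove that $1$, $\zeta_2(5)$, $\zeta_2(7)$ are linearly independent over $\mathbb Q$, with an explicit exponent of linear independence. The same argument lowers the bound on the irrationality exponent of $\zeta_2(5)$ from $20.35$ to $5.63$, and shows that at least one of $\zeta_2(9)$, $\zeta_2(11)$ is irrational. The proof uses a single matrix of divided differences and needs no machine computation; its deepest tool is the prime number theorem.
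\end{abstract}

\noindent\emph{Mathematics Subject Classification:} 11J72; 11J82; 11S80

\section{Introduction}\label{s1}

The arithmetic of the real numbers $\zeta(5),\zeta(7),\dots$ has moved far beyond the elementary argument of~\cite{Zu18}. Fauzan~\cite{Fa26} proved that $\zeta(5)$ is irrational, and his Hankel determinants were developed further in \cite{Da26,FLSZ26,La26}. A proof of the algebraic independence of the odd zeta values has even been announced~\cite{OA26}. We have not seen that text and make no use of it.

The same questions arise for the Kubota--Leopoldt values $\zeta_2(k)=L_2(k,\omega^{1-k})\in\mathbb Q_2$, which vanish for even $k\ge2$. Calegari~\cite{Ca05} proved that $\zeta_2(3)$ is irrational (see also~\cite{Be08}). The irrationality of $\zeta_2(5)$ is due to Calegari, Dimitrov and Tang~\cite{CDT}; a second proof by Lai, Sprang and Zudilin~\cite{LSZ25} bounds its irrationality exponent by $20.342\dots$. The irrationality of $\zeta_2(7)$ was obtained by Kilani, whose work we know only through the report in \cite[Section~1]{La26}. Finally, Lai~\cite{La25} showed that for each $s\ge3$ the interval $[s,2s-3]$ contains an odd $k$ with $\zeta_2(k)$ irrational. We prove the following.

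\begin{theorem}\label{t1}
The numbers $1$, $\zeta_2(5)$, $\zeta_2(7)$ are linearly independent over $\mathbb Q$. More precisely, if $b_0,b_5,b_7$ are integers and $H=\max\{|b_0|,|b_5|,|b_7|\}$ is sufficiently large, then
\begin{gather*}
|b_0+b_5\zeta_2(5)+b_7\zeta_2(7)|_2>H^{-37.07}.
\end{gather*}
When $b_7=0$, the exponent $37.07$ can be replaced by $5.63$.
\end{theorem}

\begin{theorem}\label{t2}
For every odd $s\ge5$ there is an odd $k$ with $s\le k\le(7s-15)/4$ such that $\zeta_2(k)$ is irrational. In particular, at least one of $\zeta_2(9)$, $\zeta_2(11)$ is irrational.
\end{theorem}

These results fall short of the natural goal, the irrationality of $\zeta_2(k)$ for every odd $k\ge3$, and they say nothing new about the real zeta values. We indicate in Section~\ref{s4} where the method stops.

Let $\mathbb Q_2\langle x\rangle$ be the algebra of power series whose coefficients tend to $0$, normed by the largest coefficient. The Bernoulli numbers ($B_1=-\frac12$) satisfy $|B_j|_2\le2$, so $\cB(x^j)=B_j$ defines a continuous linear functional on this algebra, the Volkenborn integral. The identities
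\begin{gather*}
\cB\bigl(f(x+1)-f(x)\bigr)=f'(0),\qquad \cB f(-1-x)=\cB f(x),\qquad \cB\bigl(f(2x)+f(2x+1)\bigr)=2\cB f(x)
\end{gather*}
are classical for monomials and extend by continuity. For $k\ge2$ and $t\in\mathbb Q_2\setminus\mathbb Z_2$, put
\begin{gather*}
Z_k(t)=\frac1{k-1}\,\cB\bigl((t+x)^{1-k}\bigr).
\end{gather*}
The standard formula for $p$-adic $L$-functions \cite[Theorem~5.11]{Wa97} reads, in this notation, $\zeta_2(k)=4^{-k}\bigl(Z_k(\frac14)+Z_k(\frac34)\bigr)$. The three identities above then give, in the same order,
\begin{gather}
Z_k(t)-Z_k(t+1)=t^{-k},\qquad Z_k\bigl(\tfrac12\bigr)=0\ \text{ for even $k$},\qquad Z_k\bigl(\tfrac12\bigr)=2^k\zeta_2(k).\label{e01}
\end{gather}

Fix an integer $m\ge2$ and an odd integer $w\ge3$. Given integers $c_3,c_5,\dots,c_w$, not all zero, the Taylor coefficients of $G=\sum_kc_kZ_k$ at $t$ are
\begin{gather*}
G_a(t)=\sum_kc_k\binom{-k}aZ_{k+a}(t),\qquad a=0,1,2,\dots.
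\end{gather*}
We are interested in the numbers
\begin{gather}
\xi_a=G_a\bigl(\tfrac12\bigr)=\sum_kc_k\binom{-k}a2^{k+a}\zeta_2(k+a),\label{e02}
\end{gather}
which vanish for odd $a$. Both theorems come from the next statement.

\begin{proposition}
Assume that
\begin{gather*}
\rho=\frac{3(w+m)}{16m\log2}<1,\qquad\text{and let}\quad\mu>\frac1{1-\sqrt\rho}.
\end{gather*}
There is a constant $C=C(m,w,\mu)>0$ with the following property. If the integers $c_3,c_5,\dots,c_w$ \textup(not all zero\textup) and $q_1,\dots,q_{2m-1}$ are at most $H$ in absolute value, then
\begin{gather*}
\max_{1\le a<2m}|\xi_a-q_a|_2\ge CH^{-\mu}.
\end{gather*}
\end{proposition}

The plan is to form the matrix of divided differences of $G$ at consecutive half-integers, each repeated $m$ times, and to make it rational by substituting $q_a$ for $\xi_a$. The number $\xi_0$ cancels in divided differences, which is why nothing is assumed about it. The resulting matrix has almost full rank, while its large minors have moderate denominators and are divisible by a high power of~$2$.

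Here is the construction. Let $n\ge4$ be even, let $T$ be the set of the $n$ numbers $t\in\frac12+\mathbb Z$ with $|t|<n/2$, and write $h=mn$. With $q_0=0$, define
\begin{gather}
y_a(t)=q_a+G_a(t)-\xi_a,\qquad J_t(u)=\sum_{a=0}^{2m-1}y_a(t)(u-t)^a\qquad\text{for}\quad t\in T.\label{e03}
\end{gather}
The $h\times h$ matrix $M$ has rows and columns indexed by the pairs $(t,a)$ with $t\in T$ and $0\le a<m$, and its entries are
\begin{gather}
M_{(t,a),(t',b)}=\sum_{\tau\in T}\Res_{u=\tau}\frac{J_\tau(u)}{(u-t)^{a+1}(u-t')^{b+1}}.\label{e04}
\end{gather}

Matrices of divided differences go back to L\"owner~\cite{Lo34}. In another basis $M$ is a Hankel matrix, so the argument belongs to the determinant method of \cite{Fa26,Zu17}. Volkenborn integrals of rational functions with fourth-order poles at half-integers, which is our case $m=2$, appear in~\cite{LSZ25}. The cancellation of the lowest zeta value is used inside a determinant in~\cite{La26}. Non-vanishing is derived from a difference equation in \cite{Da26,FLSZ26}, and our Lemma~\ref{l2} is a variant of that idea. What we add is the choice~\eqref{e04}, for which every estimate can be made in closed form.

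Section~\ref{s2} treats the denominators and the rank of $M$, and Section~\ref{s3} the real and $2$-adic size of its minors. The proofs are completed in Section~\ref{s4}. All implied constants and $o(\cdot)$ terms depend on $m$ and $w$ only. We write $v_p$ for the $p$-adic valuation.

\section{Arithmetic ingredients}\label{s2}

By \eqref{e01}, for $t\in\frac12+\mathbb Z$ the difference $S_k(t)=Z_k(t)-Z_k(\frac12)$ equals
\begin{gather*}
-\sum_{0<\tau<t}\tau^{-k}\quad\text{if}\ t>0,\qquad\quad\sum_{t\le\tau<0}\tau^{-k}\quad\text{if}\ t<0,
\end{gather*}
where $\tau$ runs over $\frac12+\mathbb Z$. Hence
\begin{gather}
y_a(t)=q_a+\sum_kc_k\binom{-k}aS_{k+a}(t)\in\mathbb Q.\label{e05}
\end{gather}
Computing the residues in \eqref{e04}, we find
\begin{gather}
M_{(t,a),(t,b)}=y_{a+b+1}(t)\label{e06}
\end{gather}
and, for $t\ne t'$,
\begin{gather}
M_{(t,a),(t',b)}=\sum_{i=0}^a\binom{-b-1}{a-i}\frac{y_i(t)}{(t-t')^{a+b+1-i}}+\sum_{i=0}^b\binom{-a-1}{b-i}\frac{y_i(t')}{(t'-t)^{a+b+1-i}}.\label{e07}
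\end{gather}
Introduce the odd integer
\begin{gather*}
\Lambda_n=\prod_{3\le p\le n/2}p^{\,n\lfloor\log_pn\rfloor}\cdot\prod_{n/2<p<n}p^{\,2(n-p)},
\end{gather*}
where the products are over primes. By the prime number theorem,
\begin{gather}
\log\Lambda_n=\frac{n^2}2+2\int_{n/2}^n(n-x)\,\mathrm dx+o(n^2)=\frac34n^2+o(n^2).\label{e08}
\end{gather}

\begin{lemma}\label{l1}
Every minor $\Delta$ of $M$ satisfies $\Lambda_n^{m(w+m)}\Delta\in\mathbb Z\bigl[\frac12\bigr]$.
\end{lemma}

\begin{proof}
Let $p$ be an odd prime. We look for weights $\sigma(t,a)\ge0$ such that
\begin{gather}
v_p\bigl(M_{(t,a),(t',b)}\bigr)\ge-\sigma(t,a)-\sigma(t',b)\label{e09}
\end{gather}
for all entries. Such weights give $v_p(\Delta)\ge-2\sum_{t,a}\sigma(t,a)$ for every minor.

Put $e=\lfloor\log_pn\rfloor$. The numbers $2\tau$ and $t-t'$, for $\tau\in T$ and distinct $t,t'\in T$, are non-zero integers of absolute value less than~$n$. Thus \eqref{e05} gives $v_p(y_i(t))\ge-e(w+i)$, and \eqref{e06}, \eqref{e07} give
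\begin{gather}
v_p\bigl(M_{(t,a),(t',b)}\bigr)\ge-e(w+a+b+1).\label{e10}
\end{gather}
We may therefore take $\sigma(t,a)=\frac12e(w+2a+1)$, and obtain $v_p(\Delta)\ge-enm(w+m)$. This settles the cases $p\le n/2$ and $p>n$.

Now let $n/2<p<n$, so that $e=1$. Call $t\in T$ \emph{inner} if $-p/2<t\le p/2$, and \emph{outer} otherwise. For inner $t$, all the $y_i(t)$ are $p$-integral by~\eqref{e05}. The inner points represent each residue class modulo $p$ exactly once, and no class contains three points of~$T$. Thus the $n-p$ outer points are pairwise incongruent, and each of them has exactly one congruent inner \emph{partner}. Define
\begin{gather*}
\sigma(t,a)=\begin{cases}w+a&\text{if $t$ is outer},\\ a+1&\text{if $t$ is the partner of an outer point},\\ 0&\text{otherwise}.\end{cases}
\end{gather*}
We check \eqref{e09}. If $t\not\equiv t'\pmod p$, the two sums in \eqref{e07} have valuations at least $-\sigma(t,a)$ and $-\sigma(t',b)$, respectively. If $t=t'$ is inner, the entry \eqref{e06} is $p$-integral. In the remaining cases, either $t=t'$ is outer, or $t$, $t'$ are an outer point and its partner in some order. Then $\sigma(t,a)+\sigma(t',b)\ge w+a+b+1$, and \eqref{e10} applies. Since
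\begin{gather*}
\sum_{t,a}\sigma(t,a)=(n-p)\sum_{a=0}^{m-1}(w+2a+1)=(n-p)m(w+m),
\end{gather*}
we get $v_p(\Delta)\ge-2(n-p)m(w+m)$, as required.
\end{proof}

\begin{lemma}\label{l2}
The rank of $M$ is greater than $h-w-2m$.
\end{lemma}

Notice that this holds for every choice of the integers $q_a$.

\begin{proof}
Put $\gamma(u)=\sum_kc_ku^{-k}$. It follows from \eqref{e01} and \eqref{e03} that
\begin{gather}
J_t(u)-J_{t+1}(u+1)=\gamma(u)+O\bigl((u-t)^{2m}\bigr)\qquad\text{whenever}\quad t,t+1\in T.\label{e11}
\end{gather}
Let $D(u)=\prod_{t\in T}(u-t)^m$. The fractions $(u-t)^{-a-1}$ with $t\in T$ and $0\le a<m$ form a basis of the space $\{P/D:\deg P<h\}$. Hence $M$ is a matrix of the bilinear form
\begin{gather*}
\langle P,Q\rangle=\sum_{\tau\in T}\Res_{u=\tau}\frac{J_\tau PQ}{D^2}
\end{gather*}
on polynomials of degree less than $h$.

Suppose that the kernel of this form has dimension at least $w+2m$. Then it contains a polynomial $P\ne0$ with $\deg P\le h-w-2m$. Let $U$ be the polynomial of degree less than $2h$ such that $U\equiv J_tP\pmod{(u-t)^{2m}}$ for all $t\in T$. The finite residues of $UQ/D^2$ sum to zero whenever $\deg Q<h$. This forces $\deg U<h$, since otherwise $Q=u^{2h-1-\deg U}$ would give a non-zero sum. Therefore the polynomial
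\begin{gather*}
F(u)=u^w\bigl(U(u)P(u+1)-U(u+1)P(u)-\gamma(u)P(u)P(u+1)\bigr)
\end{gather*}
has degree less than $2h-2m$. By \eqref{e11} it has at least $2m(n-1)=2h-2m$ zeros, counted with multiplicity. So $F=0$, and the rational function $R=U/P$ satisfies
\begin{gather*}
R(u)-R(u+1)=\gamma(u).
\end{gather*}
Choose $k$ with $c_k\ne0$, decompose both sides into partial fractions over $\mathbb C$, and add up the coefficients of $(u-\alpha)^{-k}$ over all~$\alpha$. The left-hand side gives $0$ and the right-hand side gives $c_k$, a contradiction.
\end{proof}

\section{Asymptotic behaviour}\label{s3}

A crude bound suffices for the real absolute value.

\begin{lemma}\label{l3}
Every non-zero minor $\Delta$ of $M$ satisfies $\log|\Delta|\le h\log H+O(n\log n)$.
\end{lemma}

\begin{proof}
For each $k\ge3$ the sums $S_k(t)$ are bounded independently of $t$, and $|t-t'|\ge1$ for distinct $t,t'\in T$. By \eqref{e05}--\eqref{e07} the entries of $M$ are $O(H)$. The expansion of $\Delta$ has at most $h!$ terms, each a product of at most $h$ entries.
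\end{proof}

\begin{lemma}\label{l4}
Let $\nu$ be a positive integer such that $v_2(\xi_a-q_a)\ge\nu$ for $1\le a<2m$. Then every minor $\Delta$ of $M$ of order $r$ satisfies
\begin{gather*}
v_2(\Delta)\ge\nu r-\frac{\nu^2}{16}-O(n\log n).
\end{gather*}
\end{lemma}

\begin{proof}
Let $M^*$ be the matrix defined by \eqref{e04} when each coefficient $y_a(t)$ of $J_t$ is replaced with $G_a(t)$. We first estimate the minors of $M^*$.

Consider the continuous linear functional
\begin{gather*}
\lambda(f)=\sum_k\frac{c_k}{(k-1)!}\,\cB\bigl(f^{(k-2)}\bigr)
\end{gather*}
on $\mathbb Q_2\langle x\rangle$, and the Taylor coefficients $f_{t,a}(x)=(-1)^a(t+x)^{-a-1}$ of $1/(u+x)$ at $u=t$. As all the $k$ are odd, we have $G_a(t)=-\lambda(f_{t,a})$. Applying $-\lambda$ to the identity
\begin{gather*}
\sum_{\tau\in T}\Res_{u=\tau}\frac1{(u+x)(u-t)^{a+1}(u-t')^{b+1}}=-f_{t,a}(x)f_{t',b}(x),
\end{gather*}
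we obtain
\begin{gather}
M^*_{(t,a),(t',b)}=\lambda(f_{t,a}f_{t',b}).\label{e12}
\end{gather}

Next we use the double Newton series
\begin{gather}
\frac1{\frac12+z+x}=\sum_{i,j\ge0}K_{i,j}\binom zi\binom xj,\qquad K_{i,j}=\frac{(-1)^{i+j}(i+j)!}{\frac12\cdot\frac32\cdots\bigl(i+j+\frac12\bigr)}.\label{e13}
\end{gather}
Here
\begin{gather}
v_2(K_{i,j})=v_2\bigl((i+j)!\bigr)+i+j+1\ge2i+2j-O\bigl(\log(i+j+2)\bigr).\label{e14}
\end{gather}
Since $v_2\bigl(K_{i,j}/(i!\,j!)\bigr)>i+j$, the series converges in $\mathbb Q_2\langle z,x\rangle$. The two sides of \eqref{e13} agree at all pairs of non-negative integers by Newton's interpolation formula, so they are equal in this algebra, and we may differentiate termwise. Define
\begin{gather*}
A_{(t,a),i}=\frac1{a!}\,\frac{\mathrm d^a}{\mathrm dz^a}\binom zi\bigg|_{z=t-1/2}\qquad\text{and}\qquad L_{j,j'}=\lambda\left(\binom xj\binom x{j'}\right).
\end{gather*}
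Then $f_{t,a}(x)=\sum_{i,j}A_{(t,a),i}K_{i,j}\binom xj$, and \eqref{e12} becomes a convergent product of infinite matrices,
\begin{gather}
M^*=AKLK^{\mathsf T}A^{\mathsf T}.\label{e15}
\end{gather}
An integer-valued polynomial is a $\mathbb Z$-linear combination of binomial coefficients, and
\begin{gather*}
\frac{\mathrm d}{\mathrm dx}\binom xj=\sum_{l=1}^j\frac{(-1)^{l-1}}l\binom x{j-l},\qquad\cB\binom xj=\frac{(-1)^j}{j+1}.
\end{gather*}
Only boundedly many differentiations occur in $A$ and $L$, so
\begin{gather}
v_2\bigl(A_{(t,a),i}\bigr)\ge-O\bigl(\log(i+2)\bigr),\qquad v_2(L_{j,j'})\ge-O\bigl(\log(j+j'+2)\bigr).\label{e16}
\end{gather}

Apply the Cauchy--Binet formula to finite truncations of \eqref{e15} and pass to the limit. A minor $\Delta^*$ of $M^*$ of order $l$ becomes a sum of products of five minors, indexed by four sets $I_1,\dots,I_4$ of $l$ non-negative integers each. We have $\log(i+j+2)\le\log(i+2)+\log(j+2)$. Hence, by \eqref{e14} and \eqref{e16}, such a product has valuation at least
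\begin{gather*}
\sum_{d=1}^4\sum_{i\in I_d}\phi(i),\qquad\text{where}\quad\phi(i)=2i-\kappa\log(i+2)
\end{gather*}
and $\kappa=\kappa(m,w)>0$. The function $\phi$ increases from some point on, so $\phi(i')\ge\phi(i)-O(1)$ whenever $i'\ge i$. Each inner sum is therefore at least $\sum_{i<l}\phi(i)-O(l)$, which gives
\begin{gather}
v_2(\Delta^*)\ge4l^2-O(n\log n).\label{e17}
\end{gather}

It remains to pass from $M^*$ to $M$. By \eqref{e03}, the matrix $E=M-M^*$ is given by \eqref{e04} with $J_\tau(u)$ replaced by
\begin{gather*}
-\xi_0+\sum_{i=1}^{2m-1}(q_i-\xi_i)(u-\tau)^i.
\end{gather*}
The constant $-\xi_0$ contributes nothing, because the residues of $(u-t)^{-a-1}(u-t')^{-b-1}$ sum to zero. Formulas \eqref{e06} and \eqref{e07}, applied to the other terms, show that every entry of $E$ has valuation at least $\nu-2m\log_2n$. Now $\Delta$ is a signed sum of products of a minor of $M^*$ of some order $l$, $0\le l\le r$, and a minor of $E$ of order $r-l$. By \eqref{e17}, each product has valuation at least
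\begin{gather*}
4l^2+\nu(r-l)-O(n\log n),
\end{gather*}
and the lemma follows from $4l^2-\nu l\ge-\nu^2/16$.
\end{proof}

\section{Conclusion}\label{s4}

\begin{proof}[Proof of the Proposition]
Suppose that $v_2(\xi_a-q_a)\ge\nu$ for $1\le a<2m$, where $\nu$ is a large integer. Choose the even number $n$ so that
\begin{gather*}
h=mn=\frac\nu{8\sqrt\rho}+O(1).
\end{gather*}
Lemma~\ref{l2} provides a non-zero minor $\Delta$ of $M$ of order $h-O(1)$. Since $\Lambda_n$ is odd, Lemma~\ref{l1} implies that
\begin{gather*}
2^{v_2(\Delta)}\le\Lambda_n^{m(w+m)}|\Delta|.
\end{gather*}
By \eqref{e08} and the definition of $\rho$, we have $\log_2\Lambda_n^{m(w+m)}=4\rho h^2+o(h^2)$. Lemmas~\ref{l3} and~\ref{l4} now give
\begin{gather*}
\nu h-\frac{\nu^2}{16}\le4\rho h^2+h\log_2H+o(h^2).
\end{gather*}
After division by $h$ this becomes
\begin{gather*}
\log_2H\ge\bigl(1-\sqrt\rho-o(1)\bigr)\nu\qquad\text{as}\quad\nu\to\infty,
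\end{gather*}
uniformly in the integers $c_k$ and $q_a$. Consequently $\nu\le\max\{\nu_0,\mu\log_2H\}$ for some $\nu_0=\nu_0(m,w,\mu)>0$. The Proposition follows with $C=2^{-\nu_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{t1}}]
If $b_5=b_7=0$, the inequality follows from $|b_0|_2\ge1/H$. Otherwise take $m=2$ and $w=5$. By \eqref{e02},
\begin{gather*}
\xi_1=\xi_3=0\qquad\text{and}\qquad\xi_2=192c_3\zeta_2(5)+1920c_5\zeta_2(7).
\end{gather*}
The choice $c_3=10b_5$, $c_5=b_7$, $q_1=q_3=0$, $q_2=-1920b_0$ makes
\begin{gather*}
\xi_2-q_2=1920\bigl(b_0+b_5\zeta_2(5)+b_7\zeta_2(7)\bigr).
\end{gather*}
The first inequality of the theorem follows from the Proposition, because
\begin{gather*}
\rho=\frac{21}{32\log2}=0.946768\dots\qquad\text{and}\qquad\frac1{1-\sqrt\rho}<37.066.
\end{gather*}
When $b_7=0$ we may take $w=3$ instead, and then $\rho=15/(32\log2)$ and $1/(1-\sqrt\rho)=5.6291\dots$. Finally, a non-trivial linear relation between $1$, $\zeta_2(5)$, $\zeta_2(7)$, multiplied by a large integer, would violate the first inequality.
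\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{t2}}]
Take $w=s-2$ and $m=\lceil3w/8\rceil\ge2$. Then $3(w+m)\le11m<16m\log2$, so $\rho<1$. Assume that $\zeta_2(s),\zeta_2(s+2),\dots,\zeta_2(s+2m-4)$ are all rational. Let $c_w$ be their common denominator and let the other $c_k$ be zero. By \eqref{e02} the numbers $\xi_1,\dots,\xi_{2m-1}$ are integers, and $q_a=\xi_a$ contradicts the Proposition. Since $m\le(3w+7)/8$, we have $s+2m-4\le(7s-15)/4$.
\end{proof}

The method has two clear limits. Adding $\zeta_2(9)$ to Theorem~\ref{t1} would require $m=2$ and $w=7$, for which $\rho=27/(32\log2)=1.217\dots$ exceeds~$1$. Adding $\zeta_2(3)$ would require a term of weight $k=1$ in $G$, that is, the $2$-adic digamma function. This function has a logarithmic singularity at infinity and does not arise from a functional like $\lambda$, so the proof of Lemma~\ref{l4} does not cover it. Thus the irrationality of $\zeta_2(9)$ and the linear independence of $1$, $\zeta_2(3)$, $\zeta_2(5)$, $\zeta_2(7)$ are both left open here.

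\begin{thebibliography}{99}

\bibitem{Be08}
Beukers F., Irrationality of some $p$-adic $L$-values, \emph{Acta Math. Sin. (Engl. Ser.)} \textbf{24} (2008), 663--686.

\bibitem{Ca05}
Calegari F., Irrationality of certain $p$-adic periods for small $p$, \emph{Int. Math. Res. Not.} \textbf{2005} (2005), 1235--1249.

\bibitem{CDT}
Calegari F., Dimitrov V., Tang Y., Arithmetic holonomy bounds and effective Diophantine approximation, preprint, 2025.

\bibitem{Da26}
Davidson M., The irrationality of $\zeta(5)$ and finite windows of odd zeta values, arXiv:2612.06858.

\bibitem{Fa26}
Fauzan A., $\zeta(5)$ is irrational, preprint, September 17, 2026.

\bibitem{FLSZ26}
Fischler S., Lai L., Sprang J., Zudilin W., Many more odd zeta values are irrational, arXiv:2611.16156.

\bibitem{La25}
Lai L., On the irrationality of certain $2$-adic zeta values, \emph{Int. J. Number Theory} \textbf{21} (2025), 207--235.

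\bibitem{La26}
Lai L., The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$, arXiv:2610.06838.

\bibitem{LSZ25}
Lai L., Sprang J., Zudilin W., A note on the irrationality of $\zeta_2(5)$, arXiv:2505.05005.

\bibitem{Lo34}
L\"owner K., \"Uber monotone Matrixfunktionen, \emph{Math. Z.} \textbf{38} (1934), 177--216.

\bibitem{OA26}
OpenAI, Algebraic independence of odd zeta values, preprint, December 11, 2026, as cited in arXiv:2612.21001.

\bibitem{Wa97}
Washington L.C., Introduction to cyclotomic fields, 2nd ed., \emph{Graduate Texts in Mathematics}, Vol.~83, Springer, New York, 1997.

\bibitem{Zu17}
Zudilin W., A determinantal approach to irrationality, \emph{Constr. Approx.} \textbf{45} (2017), 301--310.

\bibitem{Zu18}
Zudilin W., One of the odd zeta values from $\zeta(5)$ to $\zeta(25)$ is irrational. By elementary means, \emph{SIGMA} \textbf{14} (2018), 028, 8~pages, arXiv:1801.09895.

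\end{thebibliography}

\end{document}
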